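\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SR}{SR}

\title{Polynomial Hilbert--Schmidt Stability of Virtually Nilpotent Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
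A finitely presented group is Hilbert--Schmidt stable if unitary matrices that nearly satisfy its relations are close to a representation of the same dimension. The stability rate measures how close. Finitely generated virtually nilpotent groups are known to be stable, but the existing proofs give no rate. We prove that all of them have a polynomial rate, uniformly in the dimension. Moreover, the nearby representation can be assembled from finite quotients of polynomial order. For the Heisenberg groups we show that the exponent has to grow at least linearly with the Hirsch length. The finite quotients come from the Lie ring method for conjugacy separability growth, and they are matched with the given matrices by a Gaussian intertwiner.
\end{abstract}

\section{Introduction}

Let $\Gamma=\langle S\mid\mc R\rangle$ be a finitely presented group. We write $\tr$ for the normalized trace on $n\times n$ matrices and $\|x\|_2=(\tr x^*x)^{1/2}$. For maps $\phi,\psi:S\to U(n)$, put
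\[
\df(\phi)^2=\sum_{w\in\mc R}\|\phi(w)-1\|_2^2,\qquad d(\phi,\psi)^2=\sum_{s\in S}\|\phi(s)-\psi(s)\|_2^2 .
\]
The \textbf{stability rate} $\SR_\Gamma(\delta)$ is the supremum, over all $n$ and all $\phi$ with $\df(\phi)\le\delta$, of the distance from $\phi$ to the set of representations $\Gamma\to U(n)$. The group is \textbf{Hilbert--Schmidt stable} if $\SR_\Gamma(\delta)\to0$ as $\delta\to0$. It is \textbf{polynomially stable} if $\SR_\Gamma(\delta)=O(\delta^{1/D})$ for some $D$.

Much of the work on this subject asks which groups are stable. Hadwin and Shulman \cite{HS} showed that an amenable group is stable exactly when its traces are limits of traces of finite-dimensional representations, and they verified this for the Heisenberg group. Eckhardt and Shulman \cite{ES} proved stability for finitely generated nilpotent groups, and Levit and Vigdorovich \cite{LV} for finitely generated virtually nilpotent groups.

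Far less is known about the rate. It was introduced as a group invariant, for permutations, by Becker and Mosheiff \cite{BM}, who proved that abelian groups are polynomially stable in that setting. In the Hilbert--Schmidt norm there are polynomial bounds for almost commuting matrices \cite{Gl,FK}, and Dogon and Vidick \cite{DoV} recently obtained polynomial bounds for the lamplighter group. For nilpotent groups the question of a rate has remained open. The criterion of \cite{HS} rests on a compactness argument and on Connes' theorem \cite{Co}, and gives no bound. We know of no earlier rate even for the three-dimensional Heisenberg group. Our main result answers the question for all virtually nilpotent groups.

\begin{result}\label{thm:main}
Let $\Gamma=\langle S\mid \mc R\rangle$ be a finite presentation of a virtually nilpotent group. There exists $D\ge1$ with the following property. If $0<\epsilon\le\frac12$ and $\phi:S\to U(n)$ satisfies $\df(\phi)\le\epsilon^D$, then there is a representation $\psi:\Gamma\to U(n)$ with $d(\phi,\psi)\le\epsilon$. Moreover, $\psi$ can be chosen as a direct sum of representations whose images have order at most $\epsilon^{-D}$.
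\end{result}

\noindent In particular $\Gamma$ is polynomially stable. No extra dimensions are added, and $D$ does not depend on $n$. The proof does not provide a numerical value of $D$.

The last sentence of Theorem \ref{thm:main} has content even when $\phi$ is a representation. It leads to an effective form of the approximation of traces in \cite{ES,LV}. Here a trace is a normalized positive definite class function.

\begin{result}\label{thm:traces}
Let $\Gamma$ be a finitely generated virtually nilpotent group. There exists $D'$ such that, for every trace $\tau$ on $\Gamma$ and every $m\ge2$, some convex combination of normalized characters of quotients of order at most $m^{D'}$ is within $1/m$ of $\tau$ on the ball of radius $m$.
\end{result}

No single exponent works for all nilpotent groups, even in class two.

\begin{result}\label{thm:lower}
Let $H_m$ be the integral Heisenberg group of Hirsch length $2m+1$, with its standard presentation. There is $c_m>0$ such that $\SR_{H_m}(\delta)\ge c_m\delta^{4/m}$ for all small $\delta$.
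\end{result}

Our algebraic tool comes from the work of Der\'e and Vandeputte \cite{DV} on conjugacy separability growth. They replace a nilpotent group by a Lie ring $\mf g$ and use \emph{strong ideals} such as $q\mf g$, whose additive cosets are also cosets in the group. Bounds on determinants then tell them which $q$ separates two conjugacy classes. We use the same device to find a quotient of polynomial order that imitates the trace of an approximate representation.

Section \ref{sec:prelim} contains these estimates and two lemmas on matrices. Theorem \ref{thm:main} is proved in Section \ref{sec:upper}. We first split an approximate representation until as large a subgroup as possible acts by scalars. The trace then vanishes outside a finite extension of that subgroup; this is a quantitative version of the character theory in \cite{Ho,CM,LV}. Next we build a representation of a small finite quotient with nearly the same trace. Finally we conjugate a multiple of it onto the given matrices, using the polar part of a Gaussian matrix averaged over a F\o lner set. Random combinations of approximate intertwiners go back to Haagerup's proof \cite{Ha} of Connes' theorem. Here one such matrix suffices, so no iteration degrades the exponent. Theorem \ref{thm:lower} is proved in Section \ref{sec:heis}.

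\section{Preliminaries}\label{sec:prelim}

\subsection{Effective stability}

Until the end of Section \ref{sec:upper}, $\Gamma=\langle S\mid\mc R\rangle$ is virtually nilpotent. We write $|g|$ for the word length and $B_\rho$ for the ball of radius $\rho$. Both the growth function \cite{Gu} and the Dehn function \cite{GHR} of $\Gamma$ are bounded by polynomials. Our conventions are $[a,b]=aba^{-1}b^{-1}$ and $\ee(\theta)=\exp(2\pi i\theta)$. The operator norm of a matrix is $\|\cdot\|$, and its unnormalized Frobenius norm is $\|\cdot\|_F$.

Given $\phi:S\to U(n)$ and $g\in\Gamma$, let $\phi(g)$ be the value of $\phi$ on a chosen shortest word for $g$. We extend $\phi$ linearly to $\CC[\Gamma]$. Let $\dist_L(\phi)$ be the distance from $\phi$ to the set of direct sums of representations with images of order at most $L$.

The proof involves many parameters that are polynomial in one another. We keep track of them with Robinson's asymptotic language \cite{LR}. Fix a non-principal ultrafilter on $\mathbb N$ and a sequence of real numbers $r=(r_\nu)$ with $r_\nu\ge2$. Numbers, dimensions, matrices, group elements and subgroups will be sequences indexed by $\nu$, and statements about them are meant for almost all $\nu$. An object that does not depend on $\nu$ is called \textbf{fixed}. The group $\Gamma$ is fixed, and an object ranging over a fixed finite set may be taken to be fixed.

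\begin{definition}
A number $x$ is \textbf{moderate} if $|x|\le r^j$ for some fixed $j$, and \textbf{negligible} if $|x|\le r^{-j}$ for every fixed $j$. We write $x\approx y$ if $|x-y|$, or $\|x-y\|_2$ in the case of matrices, is negligible.

An element of $\Gamma$ is \textbf{short} if its length is moderate. A subgroup is \textbf{short} if it is generated by a subset of a ball of moderate radius. An element of $\CC[\Gamma]$ is \textbf{moderate} if it is supported on such a ball and has moderate coefficients.
\end{definition}

A positive number is either negligible or has a moderate inverse. Negligible numbers remain negligible after taking fixed roots or multiplying by moderate numbers. Suppose a quantity depends on a parameter in a finite set and is negligible for every choice of the parameter. Then its maximum is negligible, as one sees by choosing a maximizer for each $\nu$. In particular, a sum of moderately many such terms is negligible. We use these facts without comment.

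\begin{definition}
An \textbf{almost representation} is a map $\phi:S\to U(n)$ with negligible defect. Given a non-moderate number $L>1$, we call it \textbf{bad} if $\dist_L(\phi)$ is not negligible.
\end{definition}

Because the Dehn function is polynomial, an almost representation satisfies $\phi(gg')\approx\phi(g)\phi(g')$ and $\phi(g^{-1})\approx\phi(g)^*$ for short $g,g'$. It is therefore almost multiplicative on moderate elements of $\CC[\Gamma]$.

\begin{lemma}\label{lem:equiv}
Theorem \ref{thm:main} holds for $\Gamma$ if and only if there is no bad almost representation, for any choice of $r$ and $L$.
\end{lemma}
\begin{proof}
If the theorem holds, apply it with $\epsilon=\max(\df(\phi),L^{-1})^{1/D}$, which is negligible. If it fails, let $(\epsilon_\nu,\phi_\nu)$ be a counterexample for $D=\nu$. Then $\phi$ is bad for $r_\nu=1/\epsilon_\nu$ and $L_\nu=r_\nu^\nu$.
\end{proof}

\begin{lemma}\label{lem:select}
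Let $\phi=\bigoplus_i\phi_i$ be bad, where $\phi_i$ has dimension $n_i$. Let $f_i\ge0$ be such that $\sum_i\frac{n_i}{n}f_i$ is negligible. Then for some $i$ the number $f_i$ is negligible and $\dist_L(\phi_i)$ is not.
\end{lemma}
\begin{proof}
Let $\eta>0$ be a negligible upper bound for the sum. The blocks with $f_i>\sqrt\eta$ have total relative dimension at most $\sqrt\eta$. Using the trivial representation on them gives
\[
\dist_L(\phi)^2\le4|S|\sqrt\eta+\max\{\dist_L(\phi_i)^2\mid f_i\le\sqrt\eta\}.\qedhere
\]
\end{proof}

\subsection{Nilpotent groups and Lie rings}

We recall the Mal'cev correspondence from \cite[Chapter 6]{Se}. Let $G_0$ be a torsion-free nilpotent normal subgroup of finite index in $\Gamma$. The logarithm embeds $G_0$ in a rational nilpotent Lie algebra. The product becomes the Baker--Campbell--Hausdorff product $*$, and powers become multiples. The additive span of $G_0$ is a $\Gamma$-invariant lattice, and some multiple of this lattice is contained in $G_0$.

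Let $\mf g$ be such a multiple, chosen so divisible that $[\mf g,\mf g]\subset m\mf g$ for a common denominator $m$ of the coefficients of $*$. Then $\mf g\cong\ZZ^h$ is a Lie ring on which $*$ is a polynomial map with integer coefficients. Hence
\[
G=(\mf g,*)
\]
is a normal subgroup of finite index in $\Gamma$. We fix a finite generating set $S_G$ of $G$.

For every $q\ge1$ the ideal $G(q)=q\mf g$ is strong in the sense of \cite{DV}. Concretely, reduction modulo $q$ is a homomorphism for $*$. So $G(q)$ is a normal subgroup of $\Gamma$, and
\begin{equation}\label{eq:strong}
x*G(q)=x+q\mf g\quad(x\in G),\qquad [G:G(q)]=q^h .
\end{equation}

Fix a basis $e_1,\dots,e_h$ of $\mf g$ such that the submodules $\mf g_i=\langle e_i,\dots,e_h\rangle$ satisfy $[\mf g,\mf g_i]\subset\mf g_{i+1}$. Then $x*y\equiv x+y\pmod{\mf g_{i+1}}$ whenever $y\in\mf g_i$. The word length of $x\in G$ and the size of its coordinates are bounded by polynomials in each other \cite{Gu}.

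For $H\le G$, the \textbf{isolator} $\sqrt H$ is the subgroup of all elements of $G$ with a positive power in $H$. It equals $\mf g\cap\QQ H$, where the rational span $\QQ H$ has dimension equal to the Hirsch length $h(H)$. If $H$ is normal, then $G/\sqrt H$ is torsion-free nilpotent, so roots in it are unique.

\subsection{Separability in Lie rings}

The following lemma is about ordinary subgroups, not sequences. Bounds of this kind also appear in \cite{MMNV,DP}. Part (iii) is the determinant argument of \cite{DV}, applied to all elements of a ball at once.

\begin{lemma}\label{lem:alg}
There is a constant $\alpha$ such that the following holds for all $\rho\ge2$, all $Y\subset G\cap B_\rho$ and $H=\langle Y\rangle$.
\begin{enumerate}
\item[(i)] There are $z_1,\dots,z_p\in H$, with $p=h(H)$, each a product of at most $\rho^\alpha$ elements of $Y^{\pm1}$, such that the subgroups $\langle z_i,\dots,z_p\rangle$ form a central series of $H$. Every $g\in H$ is uniquely of the form $z_1^{v_1}\cdots z_p^{v_p}$, and $|v_i|\le(\rho+|g|)^\alpha$.
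\item[(ii)] Every coset of $H$ in $\sqrt H$ meets $B_{\rho^\alpha}$.
\item[(iii)] If $q>\rho^\alpha$, then $\sqrt H\,G(q)\cap B_\rho=\sqrt H\cap B_\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof, ``polynomial'' means at most $\rho^{O(1)}$.

(i) Suppose $Y\subset\mf g_i$, and let $\pi$ be the $i$-th coordinate, which is a homomorphism on $(\mf g_i,*)$. If $\pi(Y)=0$, pass to $i+1$. Otherwise choose $y_0\in Y$ with $\pi(y_0)\ne0$. The group $\pi(H)/\pi(y_0)\ZZ$ has polynomial order. So a generator of $\pi(H)$ is congruent modulo $\pi(y_0)$ to a sum of polynomially many elements of $\pi(Y)$. After correcting by a power of $y_0$, we obtain a product $z$ of polynomially many elements of $Y^{\pm1}$ such that $\pi(z)$ generates $\pi(H)$.

Let $Y'$ consist of the elements $yz^{-\pi(y)/\pi(z)}$, for $y\in Y$, and their iterated commutators with $z$. These are again products of polynomially many elements of $Y^{\pm1}$. The element $z$ normalizes $\langle Y'\rangle$, and $H=\langle Y'\rangle\langle z\rangle$. Hence $H\cap\mf g_{i+1}=\langle Y'\rangle$, and we continue with $Y'$.

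After at most $h$ steps we have elements $z_1,\dots,z_p$ whose coordinate vectors are in echelon form and of polynomial size. The exponents $v_i$ are found one at a time from the pivot coordinates, which gives their bound.

(ii) The $z_i$ form a basis of $\QQ H$. Multiply $x\in\sqrt H$ on the right by suitable powers of $z_1,z_2,\dots,z_p$, in that order, to make all its pivot coordinates polynomial. The result lies in $\QQ H$, so its other coordinates are polynomial by Cramer's rule.

(iii) Let $g\in\sqrt H\,G(q)\cap B_\rho$. By \eqref{eq:strong}, $g$ is congruent modulo $q\mf g$ to an element of $\mf g\cap\QQ H$. So $q$ divides every minor of size $p+1$ of the matrix with rows $z_1,\dots,z_p,g$. These minors are polynomial, so they vanish when $\alpha$ is large enough. Thus $g\in\mf g\cap\QQ H=\sqrt H$.
\end{proof}

\subsection{Two lemmas on matrices}

Recall that a unitary polar factor $w$ of a square matrix $x$ is a nearest unitary to $x$ for $\|\cdot\|_2$, and that $\|x-w\|_2\le\|x^*x-1\|_2$. Polar factors can be taken block by block. The first lemma is a form of the random cutting trick of Connes \cite{Co}.

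\begin{lemma}\label{lem:grid}
Let $(u_j)_{j\in J}$ be commuting unitaries, where $J$ is a fixed finite set. Let $v$ range over a fixed number of unitaries, each given with a permutation $\pi$ of $J$ such that $vu_jv^*\approx u_{\pi j}$. Then there is a partition $\mc C$ of the circle into arcs of negligible length for which the joint spectral projections $P_c$, $c\in\mc C^J$, satisfy
\[
\sum_c\|vP_cv^*-P_{\pi c}\|_2^2\approx0\qquad\text{and}\qquad v\approx\sum_cP_{\pi c}vP_c
\]
for each $v$. Here $(\pi c)_{\pi j}=c_j$.
\end{lemma}
\begin{proof}
Let $\eta>0$ be a negligible bound for all $\|vu_j-u_{\pi j}v\|_2$. Take an orthonormal joint eigenbasis $(\xi_a)$, with $u_j\xi_a=\lambda_j(a)\xi_a$. The weights $\mu(a,b)=|\langle v\xi_a,\xi_b\rangle|^2/n$ form a probability measure, and
\[
\sum_{a,b}\mu(a,b)\,|\lambda_j(a)-\lambda_{\pi j}(b)|^2\le\eta^2 .
\]
Divide the circle into $\lceil\eta^{-1/2}\rceil$ equal arcs and rotate them at random. Two points at distance $x$ are separated with probability $O(x\eta^{-1/2})$. Let $c(a)$ be the cell containing $(\lambda_j(a))_j$. By Cauchy--Schwarz, the expected mass of $\{(a,b)\mid c(b)\ne\pi c(a)\}$ is $O(\eta^{1/2})$. Choose a rotation for which this bound holds for all $v$. The mass equals $\|v-\sum_cP_{\pi c}vP_c\|_2^2$, and it is half of the sum in the statement.
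\end{proof}

We recover the known fact \cite{Gl} that a fixed number of almost commuting unitaries $u_1,\dots,u_m$ can be made to commute by a negligible change. Indeed, suppose $u_1,\dots,u_j$ commute, and apply the lemma with $v=u_{j+1}$. Replace $u_1,\dots,u_j$ by unitaries that are scalar on each block, and $u_{j+1}$ by a block-diagonal unitary.

The second lemma says that certain Gaussian matrices have few small singular values. It is in the spirit of \cite{HT}, and the proof is the leave-one-out resolvent method behind the Marchenko--Pastur law \cite{MP}.

\begin{lemma}\label{lem:gauss}
Let $n$ be non-moderate and $1\le k\le n^{1/4}$. Let $\Xi$ be an $n\times k$ matrix of independent standard complex Gaussians divided by $\sqrt n$. Let $A$ be the image of $\Xi$ under a linear map of the $n\times k$ matrices whose operator norm, for $\|\cdot\|_F$, is moderate. Suppose that
\[
\|\EE A^*A-1\|\qquad\text{and}\qquad\|\tfrac nk\,\EE AA^*-1\|_2
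\]
are negligible. Let $X$ be the $n\times n$ matrix made of $m=\lfloor n/k\rfloor$ independent copies $A_1,\dots,A_m$ of $A$, followed by zero columns. If $0<t\le1$ and $1/t$ is moderate, then $\EE\tr t(XX^*+t)^{-1}$ is at most $\sqrt t$ plus a negligible number.
\end{lemma}
\begin{proof}
Let $\sqrt v\ge1$ be a moderate bound for the norm of the linear map. Then $\EE\|A^*y\|^2\le kv\|y\|^2/n$ for every vector $y$. Put $\Sigma=m\,\EE AA^*$, so that $\Sigma\approx1$. Choose a negligible $\eta>0$ with $\EE A^*A\le1+\eta$ and $\|\Sigma-1\|_2\le\eta^2$. The spectral projection $P$ of $\Sigma$ for $[0,1-\eta)$ satisfies $\tr P\le\eta^2$ and $\Sigma+P\ge1-\eta$.

From now on write $A=A_1$, let $X'=(A_2,\dots,A_m)$, and put
\[
R=(XX^*+P+t)^{-1},\qquad R'=(X'X'^*+P+t)^{-1}.
\]
The difference $t(XX^*+t)^{-1}-tR$ has norm at most $1$ and rank at most that of $P$. Also $R\le R'$. So it suffices to bound $t\lambda$, where $\lambda=\|\EE R'\|$.

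The resolvent identity gives
\[
A^*R=(1+A^*R'A)^{-1}A^*R',\qquad 0\le R'-R\le R'AA^*R'.
\]
Since $A$ and $R'$ are independent, $\|\EE(R'-R)\|\le kv/(nt^2)$, which is negligible. For the same reason the matrix $W=\EE A^*R'A$ satisfies $0\le W\le\lambda(1+\eta)$.

We check that $A^*R'A$ is concentrated. Its entries are $\xi^*R'\zeta$, where $\xi,\zeta$ are columns of $A$. We have $\|R'\|\le t^{-1}$ and $\|R'X'\|\le t^{-1/2}$. Hence the gradient of such an entry with respect to $(A,X')$ has norm
\[
O\big(t^{-1}(\|\xi\|+\|\zeta\|)+t^{-3/2}\|\xi\|\|\zeta\|\big).
\]
The columns are Gaussian vectors with second moment at most $2$, so their fourth moments are bounded. By the Gaussian Poincar\'e inequality, each entry has variance $O(v/(nt^3))$. Therefore
\[
\Delta=(1+A^*R'A)^{-1}-(1+W)^{-1}\qquad\text{satisfies}\qquad\EE\|\Delta\|^2=O\big(k^2v/(nt^3)\big).
\]

Let $x$ be a unit eigenvector of $\EE R'$ with eigenvalue $\lambda$. Take expectations in $1=(P+t)R+\sum_iA_iA_i^*R$. By symmetry among the $A_i$,
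\[
1=\EE\langle(P+t)Rx,x\rangle+m\,\EE\langle(1+W)^{-1}A^*R'x,A^*x\rangle+m\,\EE\langle\Delta A^*R'x,A^*x\rangle .
\]
The first term is $\lambda\langle(P+t)x,x\rangle$ up to a negligible error. By independence, the second term equals
\[
\lambda m\,\EE\langle(1+W)^{-1}A^*x,A^*x\rangle\ \ge\ \frac{\lambda}{1+\lambda(1+\eta)}\langle\Sigma x,x\rangle .
\]
For the third term use H\"older's inequality and the bound $\EE\|\xi\|^4\le3(\EE\|\xi\|^2)^2$ for centred Gaussian vectors. Its absolute value is at most $2(v/t)(\EE\|\Delta\|^2)^{1/2}=O(kv^{3/2}t^{-5/2}n^{-1/2})$, which is negligible.

Consequently, up to a negligible error,
\[
t\lambda\le1-\frac{\lambda(1-\eta)}{1+\lambda(1+\eta)}\le\frac1\lambda+2\eta .
\]
If $\lambda\le t^{-1/2}$, then $t\lambda\le\sqrt t$. Otherwise the last display gives the same bound up to a negligible error.
\end{proof}

\section{General upper bound}\label{sec:upper}

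We prove Theorem \ref{thm:main} by induction on $[\Gamma:G]$. Thus we assume it for every group $\Gamma'$ with $G\le\Gamma'<\Gamma$. By Lemma \ref{lem:equiv} we may suppose, for a contradiction, that $\Gamma$ has a bad almost representation. The sequences $r$ and $L$ stay the same throughout.

\subsection{Scalar subgroups}

A matrix is \textbf{almost scalar} if it is $\approx\lambda\cdot1$ for some $\lambda$ with $|\lambda|=1$. The next proposition makes an almost central element almost scalar, without losing badness.

\begin{proposition}\label{prop:split}
Let $\phi$ be bad, and let $y\in\CC[\Gamma]$ be moderate with $\phi(y)^*\phi(y)\approx1$. Suppose that $\phi(y)$ almost commutes with $\phi(x)$ for all $x\in S_G$, and with $\phi(\gamma y\gamma^{-1})$ for all fixed $\gamma\in\Gamma$. Let $z_1,\dots,z_p$ be a fixed number of short elements with $\phi(z_i)\approx\lambda_i\cdot1$. Then there is a bad $\phi'$ such that $\phi'(y)$ is almost scalar and $\phi'(z_i)\approx\lambda_i\cdot1$.
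\end{proposition}
\begin{proof}
Let $J=\Gamma/G$, with fixed coset representatives $\gamma_j$, where the trivial coset is represented by $1$. By the remark after Lemma \ref{lem:grid}, there are commuting unitaries $u_j\approx\phi(\gamma_jy\gamma_j^{-1})$. They satisfy $\phi(s)u_j\phi(s)^*\approx u_{sj}$ for $s\in S$. Apply Lemma \ref{lem:grid} to the unitaries $\phi(s)$. The group $\Gamma$ acts on the cells $c\in\mc C^J$ through $\Gamma/G$.

Any two projections satisfy $|\tr P-\tr P'|\le\|P-P'\|_2^2$, so $\sum_c|\tr P_c-\tr P_{sc}|$ is negligible. The orbits have bounded size. Hence we can choose subspaces $V_c$ of the ranges of the $P_c$ such that $\dim V_c$ is constant on each orbit and $V_*=(\bigoplus_cV_c)^\perp$ has negligible relative dimension.

Take polar factors of the blocks $V_c\to V_{sc}$ of $\phi(s)$. This gives unitaries $\tilde\phi(s)\approx\phi(s)$ that map $V_c$ onto $V_{sc}$ and are the identity on $V_*$. Thus $\tilde\phi$ is bad, and it is the direct sum of a trivial representation and one block $\phi_O$ for each orbit $O$. Since the arcs have negligible length, $\tilde\phi(y)\approx u$ for a unitary $u$ that is scalar on every $V_c$. Apply Lemma \ref{lem:select} to the numbers
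\[
f_O=\df(\phi_O)^2+\sum_i\|\phi_O(z_i)-\lambda_i\|_2^2+\|\phi_O(y)-u_O\|_2^2 ,
\]
where $u_O$ is the corresponding block of $u$. We obtain a bad $\phi_O$ with $f_O$ negligible. If $O$ is a single cell, we take $\phi'=\phi_O$.

It remains to exclude $m=|O|>1$. Let $\Gamma'$ be the stabilizer of a cell $c\in O$, so that $G\le\Gamma'<\Gamma$. The matrices $\phi_O(\gamma)$ with $\gamma\in\Gamma'$ preserve $V_c$, and they define an almost representation of $\Gamma'$ on it. By the induction hypothesis and Lemma \ref{lem:equiv}, this is at negligible distance from a direct sum $\psi'$ of representations with images of order at most $L^{1/(2m)}$. Let $\beta_1,\dots,\beta_m$ represent $\Gamma/\Gamma'$. For $\xi\in V_c$ define
\[
\psi(\gamma)\,\phi_O(\beta_i)\xi=\phi_O(\beta_j)\,\psi'(\beta_j^{-1}\gamma\beta_i)\xi,\qquad\text{where }\gamma\beta_i\in\beta_j\Gamma'.
\]
Then $\psi$ is the representation induced from $\psi'$, and $\psi(s)\approx\phi_O(s)$ for $s\in S$. It is a direct sum of representations with images of order at most $m!\,L^{1/2}\le L$. This contradicts the badness of $\phi_O$.
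\end{proof}

\begin{definition}
A short subgroup $K\le G$, normal in $\Gamma$, is \textbf{scalar} for $\phi$ if $\phi(z)$ is almost scalar for every short $z\in K$. A pair $(\phi,K)$, with $\phi$ bad and $K$ scalar for $\phi$, is \textbf{extremal} if $h(K)$ is maximal among all such pairs.
\end{definition}

Extremal pairs exist, because the trivial subgroup is scalar and $h(K)\le h$. By Lemma \ref{lem:alg}(i), the scalar condition only has to be checked on a generating set contained in a ball of moderate radius.

\begin{lemma}\label{lem:central}
Let $(\phi,K)$ be extremal and let $g\in G$ be short. If $\phi(g)$ almost commutes with $\phi(x)$ for all $x\in S_G$, then $g\in\sqrt K$.
\end{lemma}
\begin{proof}
The matrix $\phi(g)$ almost commutes with the image of every short element of $G$, in particular with the images of the conjugates of $g$ by fixed elements. Apply Proposition \ref{prop:split} with $y=g$ and the generators $z_i$ of $K$ from Lemma \ref{lem:alg}(i). We get a bad $\phi'$ for which $K$ is scalar and $\phi'(g)$ is almost scalar.

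The normal closure of $g$ in $\Gamma$ is generated by the elements $\gamma_jg\gamma_j^{-1}$ and their iterated commutators with elements of $S_G^{\pm1}$. As $G$ is nilpotent, only a bounded number of these are non-trivial. They are short, and their images under $\phi'$ are almost scalar. So the normal subgroup $K'$ generated by $K$ and $g$ is scalar for $\phi'$. By extremality $h(K')=h(K)$, and hence $g\in\sqrt K$.
\end{proof}

The scalars are close to a true character, and also to a character of controlled finite order.

\begin{lemma}\label{lem:char}
Let $K$ be scalar for an almost representation $\phi$. There is a $\Gamma$-invariant unitary character $\chi$ of $K$ with $\phi(z)\approx\chi(z)$ for all short $z\in K$. Moreover, for every non-moderate integer $N>0$ there is a $\Gamma$-invariant homomorphism $\ell:K\to\RR$, negligible on short elements, such that $\chi'=\chi\cdot\ee(\ell)$ has order at most $N^2$.
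\end{lemma}
\begin{proof}
Take $z_1,\dots,z_p$ as in Lemma \ref{lem:alg}(i). For each $\gamma\in S\cup\{z_1^{\pm1},\dots,z_p^{\pm1}\}$ and each $i$, write $\gamma z_i\gamma^{-1}=z_1^{v_1}\cdots z_p^{v_p}$ and form the linear equation $\sum_jv_j\theta_j-\theta_i=0$. Let $M$ be the matrix of this system. It has bounded size and moderate integer entries. The relations used include a polycyclic presentation of $K$. So an assignment $z_i\mapsto\theta_i$, with values in an abelian group, defines a $\Gamma$-invariant homomorphism exactly when $M\theta=0$.

Choose $\theta^0\in[0,1)^p$ with $\phi(z_i)\approx\ee(\theta^0_i)$. Then $M\theta^0\approx b$ for an integer vector $b$. Let $\Delta$ be a non-zero minor of $M$ of maximal size, with $\Delta=1$ if $M=0$. All larger minors of the augmented matrix $(M\mid b)$ are negligible integers, so they vanish. Hence $M\theta=b$ has real solutions.

By Cramer's rule, the solutions are described by expressing some coordinates as affine functions of the remaining free ones, with moderate coefficients in $\Delta^{-1}\ZZ$. Keeping the free coordinates of $\theta^0$ gives a solution $\theta\approx\theta^0$. Rounding them to multiples of $1/N$ gives a solution $\theta'\approx\theta$ in $(N\Delta)^{-1}\ZZ^p$. Put $\chi(z_i)=\ee(\theta_i)$ and $\ell(z_i)=\theta_i'-\theta_i$. The claims follow because short elements have moderate exponents $v_i$ and $|\Delta|\le N$.
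\end{proof}

\subsection{The trace of an extremal pair}

Fix an extremal pair $(\phi,K)$ and a character $\chi$ as in Lemma \ref{lem:char}. Put
\[
I=\sqrt K,\qquad Z=\{g\in\Gamma\mid[g,x]\in I\text{ for all }x\in G\}.
\]
Both are normal subgroups of $\Gamma$. The centre of $Z/I$ has finite index, so by Schur's theorem the torsion elements of $Z/I$ form a subgroup $T_0/I$. We have $T_0\cap G=I$.

The cosets of $G$ that contain a short element of $T_0$ form a normal subgroup of $\Gamma/G$. Let $T$ be the set of elements of $T_0$ lying in these cosets. Then $T$ is normal in $\Gamma$, it contains every short element of $T_0$, and $T\cap G=I$. By Lemma \ref{lem:alg}(ii), $K$ has a transversal $\mc T$ in $T$ that lies in a ball of moderate radius. In particular $|\mc T|$ is moderate.

\begin{lemma}\label{lem:vanish}
If $g\in\Gamma\setminus T$ is short, then $\tr\phi(g)\approx0$. The same holds for every other extremal pair with the same subgroup $K$.
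\end{lemma}
\begin{proof}
The group $T$ depends only on $K$, so it suffices to treat $\phi$.

First let $g\in Z$, and assume that $\tr\phi(g)$ is not negligible. We show that $g\in T$. The automorphism of $G/K$ induced by a power $g^m$ is determined by the elements $[g^m,x]K\in I/K$ for $x\in S_G$. Hence there is a moderate $m\ge1$, divisible by $[\Gamma:G]$, such that $g^m$ is central in $G/K$. The $G$-conjugates of $gK$ lie in $gI/K$. So there is also a moderate $m'\ge1$ with $[x^{m'},g]\in K$ for all $x\in S_G$.

For $x\in S_G$ we have
\[
\phi(x^{m'})\phi(g)\phi(x^{m'})^*\approx\lambda\phi(g),\qquad\phi(x)\phi(g^m)\phi(x)^*\approx\lambda'\phi(g^m),
\]
where $\lambda=\chi([x^{m'},g])$ and $\lambda'=\chi([x,g^m])$. Taking traces in the first relation gives $\lambda\approx1$. Thus $\phi(x^{m'})$ almost commutes with $\phi(g^m)$, and the second relation yields $(\lambda')^{m'}\approx1$. It follows that $\phi(g^{mm'})$ almost commutes with $\phi(x)$. By Lemma \ref{lem:central}, $g^{mm'}\in I$. So $g$ is a short element of $T_0$, and it lies in $T$.

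Now let $g\notin Z$, and choose $x\in S_G$ with $[x,g]\notin I$. Uniqueness of roots in $G/I$ gives $[x^j,g]\notin I$ for all $j\ne0$. The conjugates $g_j=x^jgx^{-j}$ therefore satisfy
\[
g_ig_j^{-1}=x^j[x^{i-j},g]x^{-j}\in G\setminus I\qquad(i\ne j).
\]
Suppose the lemma is known for these elements whenever $i,j$ are moderate. Then for every moderate integer $J\ge1$,
\[
J\,|\tr\phi(g)|\approx\Big|\tr\sum_{j=1}^J\phi(g_j)\Big|\le\Big\|\sum_{j=1}^J\phi(g_j)\Big\|_2\approx\sqrt J ,
\]
and so $\tr\phi(g)$ is negligible.

To finish, let $I=Z_0\le Z_1\le\cdots\le G$ be the preimages of the upper central series of $G/I$. The first case covers $Z_1\setminus I$. If $g\in Z_{l+1}\setminus Z_1$, then $g_ig_j^{-1}\in Z_l\setminus I$. Induction on $l$ thus covers $G\setminus I$. One more application of the argument covers $\Gamma\setminus Z$.
\end{proof}

To describe the trace on $T$, let $\mc B$ be the quotient of $\CC[T]$ by the relations $z=\chi(z)$ for $z\in K$. This is a twisted group algebra of $T/K$, with basis $\mc T$, and $\Gamma$ acts on it by conjugation. Its irreducible representations are the irreducible unitary representations $\sigma$ of $T$ that restrict to the scalar $\chi$ on $K$. The corresponding minimal central projections are
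\[
E_\sigma=\frac{(\dim\sigma)^2}{|\mc T|}\sum_{\kappa\in\mc T}\tr\sigma(\kappa)\,\kappa^{-1},
\]
and this expression does not depend on the transversal. Two moderate elements of $\CC[T]$ with the same image in $\mc B$ have almost equal images under $\phi$. So we may apply $\phi$ to elements of $\mc B$ with moderate coefficients, and it is almost multiplicative on them.

For a $\Gamma$-orbit $O$ of such representations $\sigma$, put $E_O=\sum_{\sigma\in O}E_\sigma$. Define a function $\tau_O$ on $\Gamma$ by
\[
\tau_O(g)=\frac1{|O|}\sum_{\sigma\in O}\tr\sigma(g)\quad(g\in T),\qquad\tau_O(g)=0\quad(g\notin T).
\]
With $\mu=|\mc T|/(|O|(\dim\sigma)^2)\ge1$, the formula for $E_\sigma$ gives $\sum_{\kappa\in\mc T}\tau_O(\kappa)\kappa^{-1}=\mu E_O$. Apply this to each transversal $\kappa^{-1}\mc T$ and conjugate by $\kappa$. We obtain
\begin{equation}\label{eq:flat}
\sum_{\kappa,\kappa'\in\mc T}\tau_O(\kappa^{-1}\kappa')\,\kappa\kappa'^{-1}=\mu|\mc T|\,E_O\qquad\text{in }\mc B .
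\end{equation}

\begin{proposition}\label{prop:trace}
After replacing $\phi$ by another bad almost representation with the same $K$ and $\chi$, there is an orbit $O$ such that $\phi(E_O)\approx1$ and $\tr\phi(g)\approx\tau_O(g)$ for all short $g\in\Gamma$.
\end{proposition}
\begin{proof}
Let $O_1,\dots,O_m$ be the orbits, and put $y=\sum_l\ee(l/m)E_{O_l}$. This is a $\Gamma$-invariant unitary element of $\mc B$ with moderate coefficients. By Proposition \ref{prop:split} we may assume that $\phi(y)\approx\lambda\cdot1$. Then $(\ee(l/m)-\lambda)\phi(E_{O_l})\approx0$ for every $l$. Since $m$ is moderate, $\ee(l/m)\approx\lambda$ holds for at most one $l$. As the $E_{O_l}$ add up to $1$, we get $\phi(E_O)\approx1$ for one orbit $O$.

For $g\notin T$ the claim about the trace is Lemma \ref{lem:vanish}. Let $g\in T$ be short. By Schur's lemma, the average of the $\mc T$-conjugates of $gE_O$ is $\sum_{\sigma\in O}\tr\sigma(g)E_\sigma$. Hence
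\[
\tr\phi(g)\approx\sum_{\sigma\in O}\tr\sigma(g)\,\tr\phi(E_\sigma).
\]
Any two of the $E_\sigma$ with $\sigma\in O$ are conjugate by an element of length at most $|O|$. So the numbers $\tr\phi(E_\sigma)$ are almost equal. Their sum is $\approx1$, so each of them is $\approx1/|O|$.
\end{proof}

From now on $\phi$ is as in this proposition, and we write $\tau=\tau_O$ and $E=E_O$.

\subsection{Finite quotients with a given trace}

Strong ideals now give a small finite quotient that imitates $\tau$.

\begin{proposition}\label{prop:model}
There is a constant $C$, depending only on $\Gamma$, with the following property. For every non-moderate integer $N>0$ there is a unitary representation $\psi$ of $\Gamma$, whose dimension and image order are at most $N^C$, such that:
\begin{enumerate}
\item[(i)] $\tr\psi(g)\approx\tau(g)$ for all short $g\in\Gamma$;
\item[(ii)] $\psi|_T=\omega\cdot\psi^\circ$, where $\psi^\circ$ is a representation of $\mc B$ with $\psi^\circ(E)=1$, and $\omega$ is a character of $T$ with $\omega(\kappa)\approx1$ for short $\kappa$.
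\end{enumerate}
\end{proposition}
\begin{proof}
Take $\ell$ and $\chi'$ from Lemma \ref{lem:char}. The subgroup $K/[K,\Gamma]$ is central of index $j=|\mc T|$ in $T/[K,\Gamma]$. So the transfer $\kappa\mapsto\kappa^j$ is a homomorphism into it. The formula $\ell(\kappa)=\ell(\kappa^j)/j$ therefore extends $\ell$ to a $\Gamma$-invariant homomorphism $T\to\RR$, which is negligible on short elements. Put $\omega=\ee(\ell)$, choose $\sigma\in O$, and let $\sigma'=\omega\sigma$. On $K$, the representation $\sigma'$ is the scalar $\chi'$.

The normal subgroup $\ker\chi'$ has index at most $N^3$ in $I$. Choose a multiple $q$ of this index with $N^\alpha<q\le N^\alpha+N^3$. Since $I=\mf g\cap\QQ K$, every element of $T\cap G(q)=I\cap q\mf g$ is the $q$-th power of an element of $I$. It therefore lies in $\ker\chi'$. Hence $\sigma'$ extends to a representation of $TG(q)$ that is trivial on $G(q)$.

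Let $\psi$ be the representation of $\Gamma$ induced from this extension. It factors through $\Gamma/G(q)$, so \eqref{eq:strong} gives the bounds on its size. Its restriction to $T$ is $\omega$ times a direct sum in which all members of $O$ occur equally often. This proves (ii), and it proves (i) for $g\in T$.

The subgroup $TG(q)$ is normal, so $\tr\psi$ vanishes outside it. Suppose that a short element $g$ lies in $TG(q)$. Then $\kappa^{-1}g\in IG(q)$ for some $\kappa\in\mc T$. Lemma \ref{lem:alg}(iii), with $H=K$ and $\rho=N$, gives $\kappa^{-1}g\in I$. So $g\in T$, which completes the proof of (i).
\end{proof}

\subsection{Proof of the upper bound}

For small dimensions we use a theorem of Kazhdan \cite{Ka}. There are absolute constants $\eta_0,C_0>0$ with the following property. If $Q$ is a finite group and $f:Q\to U(n)$ satisfies $\|f(gg')-f(g)f(g')\|\le\eta\le\eta_0$ for all $g,g'$, then there is a representation $\psi:Q\to U(n)$ with $\|f(g)-\psi(g)\|\le C_0\eta$ for all $g$.

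\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n$ be the dimension of $\phi$. We show that $\dist_L(\phi)$ is negligible, which contradicts the badness of $\phi$.

\medskip\noindent\emph{Case 1: $n$ is moderate.}
Suppose that some $x\in S_G$ is not in $I$. By Lemma \ref{lem:vanish}, the Gram matrix of $\phi(x^0),\dots,\phi(x^{n^2})$ differs negligibly from the identity. These $n^2+1$ matrices are then linearly independent, which is impossible. So $I=G$, and hence $T=\Gamma$.

Take $\chi'$ from Lemma \ref{lem:char} with $N=\lfloor L^{1/3}\rfloor$. Define $f(\kappa z)=\chi'(z)\phi(\kappa)$ for $\kappa\in\mc T$ and $z\in K$. This is a function on the group $\Gamma/\ker\chi'$, which has order at most $L$, and $f(s)\approx\phi(s)$ for $s\in S$.

Since $\chi'$ is $\Gamma$-invariant, each difference $f(g)f(g')-f(gg')$ is a unimodular multiple of
\[
\phi(\kappa)\phi(\kappa')-\chi'(z)\phi(\kappa''),\qquad\text{where }\kappa,\kappa',\kappa''\in\mc T\text{ and }\kappa\kappa'=\kappa''z .
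\]
These matrices are $\approx0$. As $\|\cdot\|\le\sqrt n\|\cdot\|_2$, their operator norms are negligible too. By Kazhdan's theorem, $\dist_L(\phi)$ is negligible.

\medskip\noindent\emph{Case 2: $n$ is not moderate.}
Apply Proposition \ref{prop:model} with $N=\lfloor\min(L,n^{1/4})^{1/C}\rfloor$. We obtain $\psi$ of dimension $k\le n^{1/4}$, with image of order at most $L$.

Let $0<t\le1$ be any number with $1/t$ moderate, and put $\beta=t^{3/2}$. Balls in $\Gamma/T$ are no larger than balls in $\Gamma$. By polynomial growth there is a moderate radius at which the next ball of $\Gamma/T$ is larger by a factor of at most $1+\beta$. Let $F\subset\Gamma$ be a set of shortest representatives for the ball of that radius. For each $s\in S$, the images of $F$ and $sF$ in $\Gamma/T$ have symmetric difference of size at most $2\beta|F|$.

Let $\Xi$ be as in Lemma \ref{lem:gauss}. For short $g\in\Gamma$ put
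\[
\Xi_g=\phi(g)\,\Xi\,\psi(g)^*,\qquad Y_g=\frac1{\sqrt{\mu|\mc T|}}\sum_{\kappa\in\mc T}\Xi_{g\kappa},\qquad A=\frac1{\sqrt{|F|}}\sum_{g\in F}Y_g .
\]
The linear map $\Xi\mapsto A$ has norm at most $\sqrt{|F||\mc T|}$, which is moderate. The Gaussian second moments are
\begin{align*}
\EE\,\Xi_g^*\Xi_{g'}&=\tr(\phi(g)^*\phi(g'))\;\psi(g)\psi(g')^*,\\
\tfrac nk\,\EE\,\Xi_g\Xi_{g'}^*&=\tr(\psi(g)^*\psi(g'))\;\phi(g)\phi(g')^* .
\end{align*}
By Propositions \ref{prop:trace} and \ref{prop:model}, both traces are $\approx\tau(g^{-1}g')$. So if $gT\ne g'T$, then $\EE Y_g^*Y_{g'}$ and $\frac nk\EE Y_gY_{g'}^*$ have negligible operator norm. For $g=g'$ we use \eqref{eq:flat}. Together with Proposition \ref{prop:model}(ii), it shows that $\|\EE Y_g^*Y_g-1\|$ is negligible. Together with $\phi(E)\approx1$, it shows that $\frac nk\EE Y_gY_g^*\approx1$. Summing over $F$, we see that $A$ satisfies the hypotheses of Lemma \ref{lem:gauss}.

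Next we show that $A$ nearly intertwines $\psi$ and $\phi$. Give random $n\times k$ matrices the Hilbert norm $\|Y\|_\EE=(\EE\|Y\|_F^2/k)^{1/2}$. Then $\|x\,\Xi\,u\|_\EE=\|x\|_2$ for every $n\times n$ matrix $x$ and every unitary $u$. Up to negligible errors in this norm, the following hold for short $g,g'$:
\begin{itemize}
\item $\phi(s)Y_g\psi(s)^*=Y_{sg}$ for $s\in S$;
\item $Y_g=Y_{g'}$ if $gT=g'T$, since $\phi(z)$ and $\psi(z)$ are both close to the scalar $\chi(z)$ for short $z\in K$;
\item the $Y_g$ belonging to distinct cosets of $T$ are orthonormal.
\end{itemize}
Hence $\|\phi(s)A\psi(s)^*-A\|_\EE^2$ is at most $2\beta$ plus a negligible number.

Form $X$ from $m=\lfloor n/k\rfloor$ copies of $A$ as in Lemma \ref{lem:gauss}. Let $\Psi:\Gamma\to U(n)$ be the direct sum of $m$ copies of $\psi$ and a trivial representation. Up to negligible errors,
\begin{equation}\label{eq:two}
\EE\|\phi(s)X\Psi(s)^*-X\|_2^2\le2\beta,\qquad\EE\tr t(XX^*+t)^{-1}\le\sqrt t .
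\end{equation}

Let $w$ be a unitary polar factor of $X$, and put $X_t=(XX^*+t)^{-1/2}X$. For $x\ge0$ we have $(1-\sqrt{x/(x+t)})^2\le t/(x+t)$. Therefore
\[
\|w-X_t\|_2^2\le\tr t(XX^*+t)^{-1}.
\]
The function $x\mapsto x/\sqrt{x^2+t}$ is $t^{-1/2}$-Lipschitz, and functional calculus on Hermitian matrices preserves Lipschitz constants for $\|\cdot\|_2$. Applying this to $\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$ shows that $X\mapsto X_t$ is $t^{-1/2}$-Lipschitz. This map also commutes with multiplication by unitaries on either side. It follows that
\[
\|\phi(s)-w\Psi(s)w^*\|_2\le2\|w-X_t\|_2+t^{-1/2}\|\phi(s)X\Psi(s)^*-X\|_2 .
\]
Square this, sum over $s\in S$ and take expectations. By \eqref{eq:two}, up to a negligible error,
\[
\dist_L(\phi)^2\le|S|\big(8\sqrt t+4\beta/t\big)=12|S|\sqrt t .
\]
This holds for $t=r^{-j}$ with any fixed $j$, so $\dist_L(\phi)$ is negligible.
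\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:traces}]
By \cite{HS,LV}, every trace on $\Gamma$ is a pointwise limit of normalized traces of finite-dimensional unitary representations. Choose such a representation $\phi$ with $|\tr\phi-\tau|\le1/(2m)$ on $B_m$. Apply Theorem \ref{thm:main} to $\phi$ with $\epsilon=1/(2m^2)$. The resulting $\psi$ satisfies $\|\phi(g)-\psi(g)\|_2\le1/(2m)$ on $B_m$. Its trace is a convex combination of normalized characters of quotients of order at most $(2m^2)^D\le m^{3D}$.
\end{proof}

\section{Heisenberg groups}\label{sec:heis}

The group $H_m$ has generators $x_1,y_1,\dots,x_m,y_m,z$. Its relations say that $[x_i,y_i]=z$ and that all other pairs of generators commute. We remove one dimension from an irreducible representation, as Becker and Lubotzky \cite{BL} did for groups with property (T).

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $q\ge2$ and $n=q^m$. Let $\pi$ be the clock and shift representation of $H_m$ on $\ell^2((\ZZ/q\ZZ)^m)$, with $\pi(z)=\ee(1/q)$. For each generator $s$ choose $\phi(s)\in U(n-1)$ such that $(\phi(s)\oplus1)-\pi(s)$ has rank at most $2$. We may take $\phi(z)=\ee(1/q)$. For every relator $w$ the matrix $\phi(w)-1$ has bounded rank. Hence $\df(\phi)\le Cq^{-m/2}$, where $C$ depends only on $m$.

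Let $\psi:H_m\to U(n-1)$ be a representation, and let $\lambda$ be an eigenvalue of $\psi(z)$. The $\lambda$-eigenspace is invariant, and taking determinants on it shows that $\lambda$ is a root of unity, of order $q'$ say. Choose a joint eigenvector $\xi$ of the $\psi(x_i)$ in this eigenspace. The vectors $\psi(y_1^{b_1}\cdots y_m^{b_m})\xi$ with $0\le b_i<q'$ are joint eigenvectors with pairwise distinct eigenvalues. So $(q')^m\le n-1$, and thus $q'<q$.

It follows that $|\lambda-\ee(1/q)|\ge4/(qq')\ge4/q^2$ for every eigenvalue $\lambda$. Therefore
\[
d(\phi,\psi)\ge\|\ee(1/q)-\psi(z)\|_2\ge4/q^2 .
\]
Given a small $\delta$, take the least $q$ with $Cq^{-m/2}\le\delta$. This gives $\SR_{H_m}(\delta)\ge c_m\delta^{4/m}$.
\end{proof}

Theorem \ref{thm:lower} shows that the exponent must grow with the Hirsch length. The proof of Theorem \ref{thm:main} does not say how fast it grows.

\begin{question}
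Is there a polynomial $P$ such that every finitely generated nilpotent group $\Gamma$ satisfies $\SR_\Gamma(\delta)=O(\delta^{1/P(h(\Gamma))})$?
\end{question}

\end{document}
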